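\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{quest}[equation]{Question}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\start}{\mathsf{start}}
\newcommand{\halt}{\mathsf{halt}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\im}{im}

\title[Growth rates of Betti numbers]{On the possible growth rates of Betti numbers\\ in $p$-adic analytic towers}
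\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the rational Betti numbers in a $p$-adic analytic tower of finite covers when the corresponding $L^2$-Betti number vanishes. For abelian towers, and for first homology modulo $p$, the order of growth is an integral power of the level. We show that no such law holds in general. For every prime $p$ and every real number $0<\beta<1$, there is a closed hyperbolic $3$-manifold with a tower of covers, with deck groups $SL_n(\Z/p^i\Z)$, whose first Betti numbers grow like the $\beta$-th power of the degree. Every such exponent also occurs for the third Betti numbers in a cofinal $p$-adic analytic tower of closed $7$-manifolds. The proofs rest on an exact formula, which expresses Betti numbers by the number of inputs on which a given program does not halt.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
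\tableofcontents

\section{Introduction and statements of results}
Let $X$ be a finite connected CW-complex, $p$ a prime and $\phi:\pi_1(X)\to GL_n(\Z_p)$ a homomorphism. The kernels of the reductions of $\phi$ modulo $p^i$ define finite covers $X_i$ of $X$, which form a {\it $p$-adic analytic tower}. If $d$ is the dimension of the closure of the image of $\phi$, then the degree $[X_i:X]$ is of order $p^{di}$. Bergeron--Linnell--L\"uck--Sauer \cite[Thm.\ 1.1]{blls}, building on Harris \cite{harris} and extending a theorem of Calegari--Emerton \cite{ce1}, proved that the rational Betti numbers satisfy
\begin{equation}\label{eq:blls}
b_k(X_i)=b^{(2)}_k\cdot[X_i:X]+O\big([X_i:X]^{1-1/d}\big).
\end{equation}
Here $b_k^{(2)}$ is the $L^2$-Betti number of the cover defined by $\ker\phi$. This sharpens L\"uck's approximation theorem \cite{lueck}. See Kionke \cite{kionke} for an exposition.

If $b_k^{(2)}=0$, then \eqref{eq:blls} is only an upper bound, and the true order of growth remains to be found. This problem is discussed in \cite[Sect.\ 1.3 and 3]{blls}, with emphasis on coefficients modulo $p$. There are two general situations in which the answer is known. If the tower is abelian, the order of growth is an integral power of $p^i$ by Monsky \cite{monsky}; compare Sarnak--Adams \cite{sa}. For an arbitrary $p$-adic analytic tower the same is true of $\dim H_1(X_i,\F_p)$, the exponent being the dimension of a module over the Iwasawa algebra, cf.\ Calegari--Emerton \cite{ce2} and Emerton--Pa\v{s}k\=unas \cite{ep}. In terms of the degree, these exponents lie in $\frac1d\Z$. As far as we know, this is also the case in every published example where the order of growth of the rational Betti numbers has been determined.

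The purpose of this article is to decide which exponents occur for rational coefficients. It turns out that all of them do, already for hyperbolic $3$-manifolds. We write $a\asymp b$ if $a/b$ stays between two positive constants. Our main result is the following, cf.\ Thm.\ \ref{thm:main}.

\begin{thm}
Let $p$ be a prime and $0<\beta<1$ a real number. For all sufficiently large $n$ there are a closed hyperbolic $3$-manifold $M$ and a homomorphism $\pi_1(M)\to SL_n(\Z_p)$ with dense image, such that
$$b_1(M_i)\asymp[M_i:M]^\beta.$$
\end{thm}

The exponent is not confined to a discrete set even when the manifold and the $p$-adic group are both fixed, and it need not exist at all. Both facts are contained in the next result, cf.\ Thm.\ \ref{thm:onemanifold} and Ex.\ \ref{ex:rates}.

\begin{thm}
For every prime $p$ there is a closed hyperbolic $3$-manifold $M$ with the following property. For every set $I$ of non-negative integers there is a homomorphism $\pi_1(M)\to SL_8(\Z_p)$ with dense image, such that
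$$b_1(M_i)\asymp p^{\,43i+\#\{k\in I\,:\,k<i\}}.$$
\end{thm}

In these two theorems the growth rate is stored in the $p$-adic digits of a matrix entry. However, irrational exponents also occur for homomorphisms with integer entries, and then for all moduli at once, cf.\ Thm.\ \ref{thm:integral}.

\begin{thm}
There are a closed hyperbolic $3$-manifold $M$ and an epimorphism $\pi_1(M)\to SL_8(\Z)$ whose principal congruence covers $M(q)$, $q\geq1$, satisfy
$$b_1(M(q))\asymp q^{43+\kappa},\qquad \kappa=\log_2\tfrac{1+\sqrt5}{2}.$$
The number $\kappa$ is transcendental.
\end{thm}

The above towers are not {\it cofinal}, i.e., the homomorphisms which define them are not injective. In particular, our results say nothing about the usual congruence towers of arithmetic hyperbolic manifolds. In higher dimension we do obtain cofinal towers, so that every power $[X_i:X]^{-\gamma}$, $0<\gamma<1$, is the exact speed of convergence in L\"uck's theorem for some $p$-adic analytic tower, cf.\ Thm.\ \ref{thm:cofinal}.

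\begin{thm}
For every prime $p$ and every $0<\beta<1$ there is a closed $7$-manifold $N$ with a cofinal $p$-adic analytic tower, such that $b_3(N_i)\asymp[N_i:N]^\beta$.
\end{thm}

Calegari--Dunfield \cite{cd} and Boston--Ellenberg \cite{be} found $p$-adic analytic towers of hyperbolic $3$-manifolds in which $b_1$ vanishes at every level, and gave sufficient conditions for this to happen. We show that for finite complexes there is no effective condition which is also necessary, cf.\ Thm.\ \ref{thm:undecidable}.

\begin{thm}
Fix a prime $p$. No algorithm decides, given a finite $2$-complex $X$ and an epimorphism $\pi_1(X)\to SL_8(\Z)$, whether $b_1(X_i)=0$ for all $i$.
\end{thm}

All of these theorems are derived from one formula, Thm.\ \ref{thm:matrix}. It computes the kernel of a matrix over a group ring, at every finite level, from the behaviour of a program with four registers. The idea of running a machine on the characters of an abelian subgroup, and of reading off the outcome from the dimension of a kernel, is due to Grabowski \cite{grabowski}, following Austin's construction of irrational $L^2$-Betti numbers \cite{austin}. Both authors also use a set of integers as a parameter. Their case distinctions are made by idempotents of the group ring, which come from finite subgroups of unbounded order. A compact $p$-adic analytic group has no such subgroups, and the numbers $b_k^{(2)}$ in \eqref{eq:blls} are in fact rational, cf.\ Farkas--Linnell \cite{fl}. We average instead over {\it infinite} subgroups without first cohomology. These averages do not belong to the group ring, but they can be described by linear equations over it which have a {\it unique} solution, see Lem.\ \ref{lem:average}. The uniqueness is what allows the program to govern the leading term of a Betti number, see Ex.\ \ref{ex:cyclic}.

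Besides this, we need a topological fact, Prop.\ \ref{prop:3mfd}: every finitely presented group is a quotient of a closed hyperbolic $3$-manifold group, in such a way that corresponding normal subgroups of finite index have the same first Betti number. Its proof is a surgery argument of a familiar kind. For related constructions we refer to Cooper--Long \cite{cl} and Cochran--Masters \cite{cm}.

\section{The elementary group and some of its subgroups}
\subsection{Generalities on finite covers}
For a space or a group, $b_k$ denotes the dimension of the $k$-th rational homology. Let $\pi\to G$ be an epimorphism from a finitely generated group onto a finite group, with kernel $\pi'$. We always view $\CC[G]$ as the left regular representation, with its standard invariant inner product. By Shapiro's lemma,
\begin{equation}\label{eq:shapiro}
b_1(\pi')=\dim_\CC H^1(\pi,\CC[G]).
\end{equation}
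If $\Omega$ is a $b\times a$-matrix over a group ring $\Z[\Gamma]$ and $V$ is a $\Gamma$-module, then $\ker(\Omega|V)$ denotes the kernel of $\Omega:V^a\to V^b$. We abbreviate $\Z/q\Z$ to $\Z/q$. For fixed $k$ we have
\begin{equation}\label{eq:order}
|SL_k(\Z/q)|=q^{k^2-1}\prod_{\substack{\ell\mid q\\ \ell\textrm{ prime}}}\ \prod_{j=2}^k(1-\ell^{-j})\asymp q^{k^2-1},
\end{equation}
uniformly in $q$.

\subsection{The groups $E_n$ and $\Lambda_n$}\label{sect:groups}
Let $n=m+8$ with $m\geq0$, and let $t$ be an indeterminate. We denote by $E_n$ the subgroup of $SL_n(\Z[t])$ generated by the elementary matrices. It contains
$$\Lambda_n:=\left\{\begin{pmatrix} g& v+tw\\ 0&1\end{pmatrix}\ \Big|\ g\in SL_{n-1}(\Z),\ v,w\in\Z^{n-1}\right\}.$$
This group is isomorphic to $(\Z^{n-1})^2\rtimes SL_{n-1}(\Z)$, and hence finitely presented. Substituting $t\mapsto\theta$ defines homomorphisms
$$\phi_\theta:E_n\to SL_n(\Z_p)\quad(\theta\in\Z_p),\qquad\quad \phi_{q,\theta}:E_n\to SL_n(\Z/q)\quad(\theta\in\Z/q).$$
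Since $SL_n(\Z)\subset E_n$, the first has dense image and the second is surjective. For a subgroup $H\subset SL_n(\Z)$ we write $H_q$ for its image modulo $q$.

By Ershov--Jaikin-Zapirain \cite[Thm.\ 1.1]{ej}, the group generated by the elementary $n\times n$-matrices over a finitely generated ring has property (T) for $n\geq3$. By Shalom \cite[Thm.\ 6.7]{shalom}, a discrete group with property (T) is a quotient of a finitely presented one. We may therefore fix a finitely presented group $\Gamma_n$ with property (T) and an epimorphism $\Gamma_n\to E_n$.

\subsection{A block decomposition}\label{sect:blocks}
We cut $n\times n$-matrices into blocks of sizes $m$, $3$ and $5$, and consider four subgroups of $\Lambda_n$, placed as follows:
$$\begin{pmatrix} K&0&0\\ 0&S&A\\ 0&0&L\end{pmatrix}.$$
Here $K$ is a finitely generated subgroup of $SL_m(\Z)$, to be chosen later (trivial if $m=0$), $S=SL_3(\Z)$, and $A$ is the additive group of integral $3\times5$-matrices. The group $L$ consists of all matrices
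$$l=\begin{pmatrix} g& v+tw\\0&1\end{pmatrix},\qquad g\in SL_4(\Z),\quad v,w\in\Z^4,$$
whose first row is $(1,0,0,0,0)$. The groups $K$, $S$ and $L$ commute with each other and normalize $A$, and $K$ centralizes $A$. For $1\leq j\leq 5$, let $A_j\subset A$ be the group of matrices supported in the $j$-th column, and put
$$H_j:=A_j\rtimes S\cong\Z^3\rtimes SL_3(\Z).$$

\subsection{Weight spaces}\label{sect:weights}
Fix $q\geq1$, $\theta\in\Z/q$ and a group $G$ with
\begin{equation}\label{eq:G}
\phi_{q,\theta}(\Lambda_n)\subseteq G\subseteq SL_n(\Z/q).
\end{equation}
Then $\Lambda_n$ acts on $V=\CC[G]$. The characters of $A_q$ are
$$\chi_Y(a)=\exp\big(2\pi\sqrt{-1}\,\tr(aY)/q\big),$$
where $Y$ runs through the $5\times3$-matrices over $\Z/q$. Let $V=\bigoplus_YV_Y$ be the corresponding orthogonal decomposition. For $s\in S$ and $l\in L$, conjugation by $sl$ sends the matrix $a\in A$ to $sal^{-1}$. Hence
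\begin{equation}\label{eq:move}
sl\cdot V_Y=V_{lYs^{-1}},
\end{equation}
while $K$ preserves each $V_Y$. Let $e_j$ be the orthogonal projection of $V$ onto $V^{A_j}$. Then
\begin{equation}\label{eq:test}
e_j|_{V_Y}=\begin{cases}1&\textrm{if the $j$-th row of $Y$ is zero,}\\ 0&\textrm{otherwise.}\end{cases}
\end{equation}
As $K\times S$ normalizes $A_j$, it commutes with $e_j$. In particular, {\it on $S$-invariant vectors, $e_j$ agrees with the orthogonal projection onto $V^{H_j}$.}

\section{Averaging operators and linear equations over a group ring}
\subsection{}
A finitely generated group $H$ is called {\it FAb}, if all its subgroups of finite index have finite abelianization. Then $H^1(H,V)=0$ for every finite-dimensional complex representation $V$ with finite image, because restriction to a subgroup of finite index is injective on cohomology. Groups with property (T) are FAb, cf.\ \cite[Ch.\ 1]{bhv}. This applies to $\Gamma_n$ and to $SL_k(\Z)$, $k\geq3$.

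The groups $H_j$ are finitely presented and FAb, too. Indeed, a subgroup of finite index contains $c\Z^3\rtimes S'$ for some $c\geq1$ and some $S'$ of finite index in $S$. The abelianization of $S'$ is finite, and so is the group of coinvariants of $S'$ on $c\Z^3$, since $S'$ contains a non-trivial power of each elementary matrix.

\subsection{}
Let $H=\langle h_1,\dots,h_k\mid r_1,\dots,r_s\rangle$ be finitely presented and let $V$ be an $H$-module. A tuple $c\in V^k$ is the tuple of values of a $1$-cocycle on the generators, if and only if
$$\sum_{a=1}^k\frac{\partial r_b}{\partial h_a}\,c_a=0,\qquad 1\leq b\leq s,$$
the coefficients being the Fox derivatives. So the three conditions in the next lemma form a finite system of linear equations over $\Z[H]$, which does not depend on $V$.

\begin{lem}\label{lem:average}
Assume that $H$ is FAb and that $V$ is a finite-dimensional unitary representation of $H$ with finite image. For every $f\in V$ there is exactly one pair $(g,c)\in V\times V^k$ such that
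\begin{enumerate}
\item[(i)] $(h_a-1)g=0$ for $1\leq a\leq k$,
\item[(ii)] $c$ defines a $1$-cocycle,
\item[(iii)] $f-g=\sum_{a=1}^k(h_a^{-1}-1)c_a$.
\end{enumerate}
Moreover, $g$ is the orthogonal projection of $f$ onto $V^H$.
\end{lem}
\begin{proof}
Define $\delta:V\to V^k$ by $\delta v=((h_a-1)v)_a$. Its kernel is $V^H$ and its adjoint is $\delta^*c=\sum_a(h_a^{-1}-1)c_a$. As $H^1(H,V)=0$, condition (ii) means that $c\in\im\delta=(\ker\delta^*)^\perp$. Now $\delta^*$ maps $(\ker\delta^*)^\perp$ bijectively onto $\im\delta^*=(V^H)^\perp$. The lemma follows from $V=V^H\oplus(V^H)^\perp$.
\end{proof}

The assumption on $H$ cannot be dropped, and this is the reason for introducing the group $S$.

\begin{ex}\label{ex:cyclic}
Let $H\cong\Z$ be generated by an elementary matrix with off-diagonal entry $1$, and let $V=\CC[SL_8(\Z/q)]$. Conditions (i)--(iii) still determine $g$. But $c$ is determined only up to $V^H$, which has dimension $\asymp q^{62}$. These extra solutions would hide the ones which we are going to count, whose space has dimension $O(q^{44})$.
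\end{ex}

\section{Programs and kernels of matrices}
\subsection{Definition of a program}
Our programs have four registers $z_1,\dots,z_4$. In each step they test one register for zero and then apply an element of $L$.

\begin{defn}
A {\it program} $\cP$ is a finite set $\Sigma$ of {\it states}, containing two distinct elements $\start$ and $\halt$, together with the following data for each $\sigma\neq\halt$: an index $j(\sigma)\in\{1,2,3,4\}$, two states $\sigma^0,\sigma^1\in\Sigma$ and two elements $l_\sigma^0,l_\sigma^1\in L$.
\end{defn}

Let $R$ be a $\Z/q$-module, $u\in R$ and $\theta\in\Z/q$. We let $t$ act on $R$ by $\theta$. Then $L$ acts on columns $(z_1,\dots,z_4,u)^{\sf T}\in R^5$ without changing $z_1$ or $u$. A {\it configuration} is a pair $(\sigma,Y)$ of a state and such a column. If $\sigma\neq\halt$, its {\it successor} is
$$(\sigma^0,l^0_\sigma Y)\quad\textrm{if }z_{j(\sigma)}=0,\qquad\qquad(\sigma^1,l^1_\sigma Y)\quad\textrm{if }z_{j(\sigma)}\neq0.$$
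The {\it run} of $\cP$ over $(R,u)$ with {\it input} $x\in R$ is the sequence of iterated successors of $(\start,(x,0,0,0,u)^{\sf T})$. It {\it halts}, if it reaches the state $\halt$. When describing programs, we write $z_j\leftarrow z_j\pm1$ and $z_j\leftarrow z_j+t$ for the elements of $L$ which add $\pm u$ and $\theta u$ to $z_j$. A step without a test is obtained by making the two branches equal.

\begin{defn}
For $r\geq1$ and $\theta\in\Z/r$, let $\nu_\cP(r,\theta)$ be the number of inputs $x\in\Z/r$ for which the run of $\cP$ over $(\Z/r,1)$ does {\it not} halt. For $\theta\in\Z/q$ we put
$$Z_\cP(q,\theta):=\sum_{r\mid q}J_3(r)\,\nu_\cP(r,\theta\bmod r),$$
where $J_3(r)=r^3\prod_{\ell\mid r}(1-\ell^{-3})$ is the number of elements of order $r$ in $(\Z/q)^3$.
\end{defn}

We have $\sum_{r\mid q}J_3(r)=q^3$ and $J_3(q)\geq q^3/\zeta(3)$. So, if $\nu_\cP(r,\theta)\leq\nu_\cP(q,\theta)$ for all $r\mid q$, then
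\begin{equation}\label{eq:Z}
\zeta(3)^{-1}q^3\,\nu_\cP(q,\theta)\leq Z_\cP(q,\theta)\leq q^3\,\nu_\cP(q,\theta).
\end{equation}

\subsection{}
In our application the registers are the rows of a weight $Y$, so that $R=(\Z/q)^3$. The next lemma reduces this situation to cyclic groups.

\begin{lem}\label{lem:prefix}
For every program $\cP$ there is a program $\cP^\sharp$ with the following property. For all $q$ and $\theta$, and for $R=(\Z/q)^3$, there are exactly $Z_\cP(q,\theta)$ pairs $(x,u)\in R^2$ such that the run of $\cP^\sharp$ over $(R,u)$ with input $x$ does not halt.
\end{lem}
\begin{proof}
We put the following four steps in front of $\cP$.
\begin{enumerate}
\item Apply $z_2\leftarrow z_2+z_1$ and go to (2).
\item If $z_2=0$, go to (4). Otherwise apply $z_2\leftarrow z_2-1$, $z_3\leftarrow z_3+1$ and go to (3).
\item If $z_3=0$, halt. Otherwise go to (2).
\item Apply $z_3\leftarrow z_3-z_1$ and go to the starting state of $\cP$.
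\end{enumerate}
Let $r$ be the order of $u$. After $k$ passes through the loop, $z_2=x-ku$ and $z_3=ku$. If $x\notin\Z u$, then $z_2$ never vanishes and the run halts after $r$ passes. If $x=ku$ with $0\leq k<r$, the loop is left after $k$ passes, and $\cP$ is started with registers $(x,0,0,0)$. From then on the registers stay in $\Z u\cong\Z/r$, and the run is that of $\cP$ over $(\Z/r,1)$ with input $k$. Summing over $u$ gives the claim.
\end{proof}

\subsection{The matrix attached to a program}
We can now prove the formula on which all our results depend.

\begin{thm}\label{thm:matrix}
Let $\cP$ be a program and $K\subset SL_m(\Z)$ a finitely generated subgroup. There is a matrix $\Omega$ over $\Z[\Lambda_n]$, such that for all $q\geq1$, all $\theta\in\Z/q$ and all $G$ as in \eqref{eq:G},
$$\dim\ker(\Omega|\CC[G])=\frac{|G|}{|K_q|\,|SL_3(\Z/q)|\,q^{15}}\;Z_\cP(q,\theta).$$
\end{thm}
\begin{proof}
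Let $\Sigma$ be the set of states of $\cP^\sharp$, and put $V=\CC[G]$ and $C=K\times S$. We identify a weight $Y$ with the column of its five rows, which are elements of $R=(\Z/q)^3$. Then $V^\Sigma$ is the orthogonal sum of subspaces $V_{(\sigma,Y)}$ indexed by configurations, $V_{(\sigma,Y)}$ being the copy of $V_Y$ in the slot $\sigma$. Define an operator $T$ on $V^\Sigma$ by
\begin{equation}\label{eq:T}
(Tf)_\tau:=\sum_{\sigma:\ \sigma^0=\tau}l^0_\sigma\,e_{j(\sigma)}f_\sigma+\sum_{\sigma:\ \sigma^1=\tau}l^1_\sigma\,(f_\sigma-e_{j(\sigma)}f_\sigma),
\end{equation}
the sums ranging over $\sigma\neq\halt$. By \eqref{eq:move} and \eqref{eq:test}, $T$ kills $V_{(\halt,Y)}$ and maps every other $V_{(\sigma,Y)}$ isometrically onto the subspace indexed by the successor of $(\sigma,Y)$. Consequently, the powers of $T$ are bounded. Moreover, $T$ commutes with $C$. Let $\iota:V\to V^\Sigma$ be the inclusion of the slot $\start$.

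Consider the following conditions on $(v,f)\in V\times V^\Sigma$:
\begin{enumerate}
\item[(a)] $v$ is fixed by $A_2$, $A_3$ and $A_4$,
\item[(b)] $2f-Tf=\iota v$,
\item[(c)] $f_\halt=0$,
\item[(d)] $v$ and all $f_\sigma$ are fixed by $C$.
\end{enumerate}
We first solve this system. Call $Y$ {\it initial}, if it is of the form $(x,0,0,0,u)^{\sf T}$. Condition (a) says that $v=\sum v_Y$, with $v_Y\in V_Y$ and $Y$ initial. Condition (b) has the unique solution
$$f=\sum_{k\geq0}2^{-k-1}T^k\iota v.$$
Let $\cN$ be the set of initial $Y$ for which the run from $(\start,Y)$ does not halt. For $Y\in\cN$, the vector $v_Y$ does not contribute to $f_\halt$. If $Y\notin\cN$ is initial, the run ends after some number $k$ of steps in a configuration $(\halt,Y')$, and $v_Y$ contributes a vector of norm $2^{-k-1}\|v_Y\|$ in $V_{Y'}$. As $Y'$ has the same first and fifth rows as $Y$, distinct $Y$ give distinct $Y'$, so these contributions cannot cancel. Hence (c) holds if and only if $v_Y=0$ for all $Y\notin\cN$. Finally, if $v$ is fixed by $C$, then so is $f$. Therefore $(v,f)\mapsto v$ identifies the space of solutions of (a)--(d) with
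$$U:=\Big(\bigoplus_{Y\in\cN}V_Y\Big)^C.$$

Next, we compute $\dim U$. Let $e_\cN\in\CC[A_q]$ be the sum of the primitive idempotents of the characters $\chi_Y$, $Y\in\cN$, and let $e_C$ be the average of the elements of $C_q$. The set $\cN$ is stable under $S$, because $Y\mapsto Ys^{-1}$ commutes with $L$ and preserves the vanishing of a row. So $e_\cN$ and $e_C$ commute, and $U=e_Ce_\cN\,\CC[G]$. The dimension of $U$ is the trace of the idempotent $e_Ce_\cN$ on $\CC[G]$, which is $|G|$ times its coefficient at the identity. Since $C_q\cap A_q=\{1\}$, we obtain
$$\dim U=|G|\cdot\frac1{|C_q|}\cdot\frac{|\cN|}{|A_q|}.$$
Here $|C_q|=|K_q|\,|SL_3(\Z/q)|$ and $|A_q|=q^{15}$, while $|\cN|=Z_\cP(q,\theta)$ by Lem.\ \ref{lem:prefix}.

It remains to write the system over $\Z[\Lambda_n]$. Conditions (a), (c) and (d) amount to finitely many equations of this kind. The only terms in (b) which are not given by the group ring are the vectors $e_{j(\sigma)}f_\sigma$ in \eqref{eq:T}. For each $\sigma\neq\halt$ we introduce new unknowns $g_\sigma$ and $c_\sigma$. We impose on $(f_\sigma,g_\sigma,c_\sigma)$ the equations of Lem.\ \ref{lem:average} for the group $H_{j(\sigma)}$, and replace $e_{j(\sigma)}f_\sigma$ by $g_\sigma$ in \eqref{eq:T}. By that lemma, the new unknowns exist and are unique for any given $f$. By (d) and the last sentence of Sect.\ \ref{sect:weights}, they satisfy $g_\sigma=e_{j(\sigma)}f_\sigma$. So the space of solutions of the new system is again isomorphic to $U$. Its matrix $\Omega$ has entries in $\Z[\Lambda_n]$ and does not depend on $q$, $\theta$ or $G$.
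\end{proof}

\subsection{Three programs}\label{sect:programs}
In this subsection all runs are over $(\Z/r,1)$, and registers are identified with integers in $[0,r)$.

We begin with a subroutine which divides $z_j$, $j\in\{2,3\}$, by a fixed integer $b\geq2$. It has states $D_0,\dots,D_{b-1}$ and is entered at $D_0$ with $z_4=0$. In the state $D_\rho$ it tests $z_j$ and proceeds as follows:
\begin{itemize}
\item If $z_j\neq0$ and $\rho<b-1$, apply $z_j\leftarrow z_j-1$ and go to $D_{\rho+1}$.
\item If $z_j\neq0$ and $\rho=b-1$, apply $z_j\leftarrow z_j-1$, $z_4\leftarrow z_4+1$ and go to $D_0$.
\item If $z_j=0$, apply $(z_j,z_4)\leftarrow(z_4,-z_j)$ and leave by the exit numbered $\rho$.
\end{itemize}
All of these moves lie in $L$. At the end $z_j$ has been replaced by $\lfloor z_j/b\rfloor$, the register $z_4$ is zero again, and the number of the exit is the remainder. A program can remember the previous remainder during the next division, by using one copy of the subroutine for each of its values.

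\begin{lem}\label{lem:digits}
For every prime $p$ there is a program $\cP$, such that for all $\theta=\sum_k\theta_kp^k\in\Z_p$, $0\leq\theta_k<p$, and all $i\geq0$,
$$\nu_\cP(p^i,\theta)=p^{s_i(\theta)},\qquad s_i(\theta):=\#\{k<i\,:\,\theta_k\neq0\}.$$
\end{lem}
\begin{proof}
The program applies $z_2\leftarrow z_2+z_1$ and $z_3\leftarrow z_3+t$. Then it repeats the following: divide $z_2$ by $p$, divide $z_3$ by $p$, and halt if the first remainder is non-zero and the second is zero. The successive remainders are the digits of the input $x$ and of $\theta\bmod p^i$, followed by zeros. So the run does not halt if and only if the digits of $x$ vanish at all places $k<i$ with $\theta_k=0$.
\end{proof}

\begin{lem}\label{lem:fibonacci}
There is a program $\cP$, such that $\nu_\cP(r,0)$ is a non-decreasing function of $r$ and $\nu_\cP(r,0)\asymp r^\kappa$, where $\kappa=\log_2\frac{1+\sqrt5}2$.
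\end{lem}
\begin{proof}
The program applies $z_2\leftarrow z_2+z_1$, keeps dividing $z_2$ by $2$, and halts when two consecutive remainders are equal to $1$. So $\nu_\cP(r,0)$ counts the integers in $[0,r)$ without two adjacent binary digits $1$. This number is non-decreasing in $r$, and for $r=2^k$ it is the Fibonacci number $F_{k+2}\asymp2^{\kappa k}$.
\end{proof}

Recall that a {\it two-counter machine} acts on two non-negative integers. Each of its instructions either increases a counter by $1$, or tests a counter for zero and decreases it if it is positive.

\begin{lem}\label{lem:minsky}
From a two-counter machine one can effectively construct a program $\cP$, such that $\nu_\cP(r,0)=r$ if the machine, started at $(0,0)$, stops after fewer than $r$ steps, and $\nu_\cP(r,0)=0$ otherwise.
\end{lem}
\begin{proof}
The program ignores its input and executes the instructions of the machine on $z_2$ and $z_3$. Before each instruction it applies $z_4\leftarrow z_4+1$ and halts if $z_4=0$. If the machine stops, the program enters an endless loop. At most $r-1$ instructions are executed, so the counters stay below $r$ and the simulation is faithful.
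\end{proof}

\section{From matrices to groups and to hyperbolic $3$-manifolds}
\subsection{}
The first step is a standard computation with cocycles.

\begin{lem}\label{lem:group}
Let $\Gamma$ be a finitely presented group and $\Omega$ a $b\times a$-matrix over $\Z[\Gamma]$. There are a finitely presented group $\pi$ and an epimorphism $\pi\to\Gamma$, such that for every $\Gamma$-module $V$,
$$H^1(\pi,V)\cong H^1(\Gamma,V)\oplus\ker(\Omega|V).$$
\end{lem}
\begin{proof}
Write $\Omega_{jk}=\sum_\gamma\Omega_{jk}(\gamma)\gamma$. Let $\pi$ be the quotient of the free product of $\Gamma$ and the free group on $y_1,\dots,y_a$ by the relators
$$w_j=\prod_{k,\gamma}(\gamma y_k\gamma^{-1})^{\Omega_{jk}(\gamma)},\qquad1\leq j\leq b,$$
the factors being taken in any order. We map $\pi$ onto $\Gamma$ by killing the $y_k$. A cocycle $c$ on the free product is given by a cocycle on $\Gamma$ and arbitrary values $c(y_k)$. As $y_k$ acts trivially on $V$, we have $c(\gamma y_k\gamma^{-1})=\gamma c(y_k)$ and hence $c(w_j)=\sum_k\Omega_{jk}c(y_k)$. So $c$ descends to $\pi$ if and only if $(c(y_k))_k\in\ker(\Omega|V)$. Coboundaries vanish on the $y_k$, and the lemma follows.
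\end{proof}

\subsection{}
For the second step we use two results on $3$-manifolds. By Myers \cite[Thm.\ 1.1]{myers} and Thurston's hyperbolization theorem for Haken manifolds, every non-empty link in a closed, connected, orientable $3$-manifold is homotopic to a link whose complement is hyperbolic of finite volume. By Thurston's Dehn filling theorem \cite[Thm.\ 2.6]{thurston}, a filling of all cusps of such a complement is hyperbolic, provided that a finite set of slopes is avoided at each cusp.

\begin{prop}\label{prop:3mfd}
Let $\pi$ be a finitely presented group. There are a closed, orientable, hyperbolic $3$-manifold $M$ and an epimorphism $\pi_1(M)\to\pi$ with the following property. If $\pi'\subset\pi$ is normal of finite index and $\tilde M$ is the corresponding cover of $M$, then $b_1(\tilde M)=b_1(\pi')$.
\end{prop}
\begin{proof}
Choose a finite presentation of $\pi$ with at least one relator, and let $X$ be its $2$-complex. Let $B$ be the orientable $4$-dimensional handlebody with one $0$-handle and one $1$-handle for each generator. The group $\pi_1(\partial B)\cong\pi_1(B)$ is free on the generators. Represent the relators by a link in $\partial B$ with hyperbolic complement, and fix a framing of it. For $h\geq0$, let $W_h$ be obtained from $B$ by attaching $2$-handles along the link, after adding $h$ twists to the framing of each component. Then $W_h$ is homotopy equivalent to $X$. For large $h$, the boundary $\partial W_h$ is hyperbolic. As $W_h$ is built from $\partial W_h$ by handles of index at least $2$, the map $\pi_1(\partial W_h)\to\pi_1(W_h)=\pi$ is surjective.

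Let a tilde denote the covers defined by $\pi'$, and put $G=\pi/\pi'$. The space $H_2(\tilde W_h,\Q)$ is the space of cellular $2$-cycles $x=\sum_\sigma x_\sigma\sigma$ of $\tilde X$, for every $h$. Write $\|x\|^2=\sum_\sigma x_\sigma^2$, and let $Q_h(x)$ be the self-intersection number of $x$ in $\tilde W_h$. We claim that, for a suitable orientation,
\begin{equation}\label{eq:forms}
Q_h(x)=Q_0(x)+h\|x\|^2\qquad\textrm{and}\qquad|Q_0(x)|\leq c\,\|x\|^2,
\end{equation}
with a constant $c$ which does not depend on $\pi'$.

For the first assertion we may assume that $x$ is integral. Each component of the link lifts homeomorphically to $\partial\tilde B$, and the lifts $k_\sigma$ are indexed by the $2$-cells $\sigma$ of $\tilde X$. As $x$ is a cycle and $H_1(\partial\tilde B)\cong H_1(\tilde B)$, the $1$-cycle $z=\sum_\sigma x_\sigma k_\sigma$ bounds in $\partial\tilde B$. Then $Q_h(x)=\lk(z,z_h)$, where $z_h$ is the push-off of $z$ along the framings, cf.\ \cite[Sect.\ 4.5]{gs}. In the complement of the lifted link, $z_h-z_0$ is homologous to $h\sum_\sigma x_\sigma\mu_\sigma$, where $\mu_\sigma$ is the meridian of $k_\sigma$. Since $\lk(z,\mu_\sigma)=x_\sigma$, the first assertion follows.

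For the second assertion, choose two maps $X\to W_0$, both homotopic to the given homotopy equivalence and in general position with respect to each other. They meet in a finite number $c$ of transverse intersection points, each of which lies in open $2$-cells for both maps. We compute $Q_0(x)$ from the lifts of these two maps. The points above one given intersection point contribute $\pm\sum_{g\in G}x_{g\sigma}x_{g\tau}$, for certain $2$-cells $\sigma,\tau$ of $\tilde X$. By the Cauchy--Schwarz inequality this is at most $\|x\|^2$ in absolute value. This proves \eqref{eq:forms}.

Now fix $h>c$ so large that $M:=\partial W_h$ is hyperbolic. By \eqref{eq:forms}, the intersection form of $\tilde W_h$ is positive definite for every $\pi'$. So, by Poincar\'e--Lefschetz duality, the first map in the exact sequence of rational homology groups
$$H_2(\tilde W_h)\to H_2(\tilde W_h,\tilde M)\to H_1(\tilde M)\to H_1(\tilde W_h)\to H_1(\tilde W_h,\tilde M)$$
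is an isomorphism. The last group is isomorphic to $H^3(\tilde X,\Q)=0$. Hence $b_1(\tilde M)=b_1(\tilde W_h)=b_1(\pi')$.
\end{proof}

\subsection{}
Putting the pieces together, we obtain an exact formula for first Betti numbers.

\begin{cor}\label{cor:formula}
Let $\cP$ be a program and $K\subset SL_m(\Z)$ a finitely generated subgroup. There are a closed hyperbolic $3$-manifold $M$ and an epimorphism $\pi_1(M)\to E_n$, such that for all $q\geq1$ and $\theta\in\Z/q$ the cover $M(q,\theta)$ defined by $\phi_{q,\theta}$ satisfies
$$b_1(M(q,\theta))=\frac{|SL_n(\Z/q)|}{|K_q|\,|SL_3(\Z/q)|\,q^{15}}\;Z_\cP(q,\theta).$$
\end{cor}
\begin{proof}
Lift the matrix $\Omega$ of Thm.\ \ref{thm:matrix} to $\Z[\Gamma_n]$ and let $\pi\to\Gamma_n$ be given by Lem.\ \ref{lem:group}. Apply Prop.\ \ref{prop:3mfd} to $\pi$. For $G=SL_n(\Z/q)$ we have $H^1(\Gamma_n,\CC[G])=0$, since $\Gamma_n$ is FAb. So \eqref{eq:shapiro} shows that $b_1(M(q,\theta))=\dim\ker(\Omega|\CC[G])$.
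\end{proof}

\section{Results on growth rates}
\subsection{Towers with group $SL_8$}
For a set $I$ of non-negative integers we put $\theta_I:=\sum_{k\in I}p^k\in\Z_p$. Then $s_i(\theta_I)=\#\{k\in I:k<i\}$.

\begin{thm}\label{thm:onemanifold}
For every prime $p$ there is a closed hyperbolic $3$-manifold $M$ with the following property. For every set $I$ of non-negative integers there is a homomorphism $\pi_1(M)\to SL_8(\Z_p)$ with dense image, such that
$$b_1(M_i)\asymp p^{43i+s_i(\theta_I)}.$$
The implied constants are absolute.
\end{thm}
\begin{proof}
Apply Cor.\ \ref{cor:formula} with $n=8$ to the program of Lem.\ \ref{lem:digits}, and compose $\pi_1(M)\to E_8$ with $\phi_{\theta_I}$. By \eqref{eq:order}, we get for $i\geq1$
$$b_1(M_i)=p^{40i}\prod_{j=4}^8(1-p^{-j})\cdot\Big(1+(1-p^{-3})\sum_{k=1}^ip^{3k+s_k(\theta_I)}\Big).$$
The assertion follows from \eqref{eq:Z}.
\end{proof}

\begin{ex}\label{ex:rates}
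Every sequence of integers which starts at $0$ and has increments $0$ or $1$ is of the form $s_i(\theta_I)$. The sequence $\lfloor\alpha i\rfloor$, $0\leq\alpha\leq1$, gives $b_1(M_i)\asymp p^{(43+\alpha)i}$. A sequence of the form $\gamma\log_pi+O(1)$, $\gamma>0$, gives $b_1(M_i)\asymp i^\gamma p^{43i}$. If $I$ is the union of the intervals $[(2k)!,(2k+1)!)$, then $\frac1i\log_pb_1(M_i)$ has lower limit $43$ and upper limit $44$, so there is no growth exponent.
\end{ex}

\begin{thm}\label{thm:integral}
There are a closed hyperbolic $3$-manifold $M$ and an epimorphism $\pi_1(M)\to SL_8(\Z)$ whose principal congruence covers satisfy $b_1(M(q))\asymp q^{43+\kappa}$ for $q\geq1$. The number $\kappa=\log_2\frac{1+\sqrt5}2$ is transcendental.
\end{thm}
\begin{proof}
Apply Cor.\ \ref{cor:formula} with $n=8$ to the program of Lem.\ \ref{lem:fibonacci}, and substitute $t\mapsto0$. The estimate follows from \eqref{eq:order} and \eqref{eq:Z}. As $2^\kappa$ is an algebraic unit different from $1$, the number $\kappa$ is irrational. By the Gelfond--Schneider theorem it is then transcendental.
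\end{proof}

\subsection{Arbitrary exponents}
In order to move the integral part of the exponent we use the group $K$.

\begin{lem}\label{lem:K}
Let $j=j(m)$ be integers such that $j/m^2$ tends to a limit in $(0,1)$ as $m\to\infty$. For all large $m$ there is a finitely generated subgroup $K\subset SL_m(\Z)$ with $|K_q|\asymp q^j$.
\end{lem}
\begin{proof}
Write $j+1=km+a$ with $0\leq a<m$. Then $k/m$ tends to the same limit. So, for large $m$, we have $2\leq k<m$ and $a\leq\lfloor(m-k)^2/4\rfloor$. We may thus choose $a$ positions in an off-diagonal rectangular block of $SL_{m-k}$. Let $P\cong\Z^a$ be the group of integral unipotent matrices whose off-diagonal entries are supported in these positions. Let $K$ consist of all block upper triangular integral matrices with diagonal blocks in $SL_k(\Z)$ and $P$. Then
$$|K_q|=|SL_k(\Z/q)|\,q^{k(m-k)+a}\asymp q^{km-1+a}=q^j.\qedhere$$
\end{proof}

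\begin{thm}\label{thm:main}
Let $p$ be a prime and $0<\beta<1$. For all sufficiently large $n$ there are a closed hyperbolic $3$-manifold $M$ and a homomorphism $\pi_1(M)\to SL_n(\Z_p)$ with dense image, such that $b_1(M_i)\asymp[M_i:M]^\beta$.
\end{thm}
\begin{proof}
Let $d=n^2-1$ and write
\begin{equation}\label{eq:choice}
\beta d=D+\alpha,\qquad D\in\Z,\quad0<\alpha\leq1,\qquad j:=d-20-D.
\end{equation}
Then $j/m^2\to1-\beta$, so for large $n$ Lem.\ \ref{lem:K} provides a group $K$ with $|K_q|\asymp q^j$. Choose $I$ with $s_i(\theta_I)=\lfloor\alpha i\rfloor$. Apply Cor.\ \ref{cor:formula} to $K$ and the program of Lem.\ \ref{lem:digits}, and compose with $\phi_{\theta_I}$. By \eqref{eq:order} and \eqref{eq:Z},
$$b_1(M_i)\asymp p^{(d-j-8-15)i}\cdot p^{3i+\alpha i}=p^{\beta di}.$$
As $[M_i:M]=|SL_n(\Z/p^i)|\asymp p^{di}$, the theorem follows.
\end{proof}

\begin{thm}\label{thm:cofinal}
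Let $p$ be a prime and $0<\beta<1$. For all sufficiently large $n$ there are a closed $7$-manifold $N$ and an injective homomorphism $\pi_1(N)\to SL_n(\Z_p)$, such that $b_3(N_i)\asymp[N_i:N]^\beta$.
\end{thm}
\begin{proof}
The closure of $\phi_\theta(\Lambda_n)$ is $\Z_p^{n-1}\rtimes SL_{n-1}(\Z_p)$, which has dimension $d=n^2-n-1$. With this $d$, define $\alpha$ and $j$ by \eqref{eq:choice}, and choose $K$ by Lem.\ \ref{lem:K}. The restriction of $\phi_\theta$ to $\Lambda_n$ is injective as soon as $\theta\notin\Q$.

We claim that there are a program $\cP$ and an irrational $\theta\in\Z_p$ with $Z_\cP(p^i,\theta)\asymp p^{(3+\alpha)i}$. If $\alpha=1$, take a program which never halts and any irrational $\theta$. If $\alpha<1$, take the program of Lem.\ \ref{lem:digits} and the set $I$ with $s_i(\theta_I)=\lfloor\alpha i\rfloor$. There are infinitely many $k$ with $k\notin I$ and $k+1\in I$. Replacing $k+1$ by $k$ for any collection of these $k$ changes each $s_i$ by at most $1$. This yields uncountably many suitable values of $\theta$, and one of them is irrational.

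Let $\Omega$ be the matrix of Thm.\ \ref{thm:matrix}, say of size $b\times a$. Take the wedge of a finite presentation complex of $\Lambda_n$ with $b$ two-spheres. These spheres generate a free $\Z[\Lambda_n]$-submodule of $\pi_2$. Attach $a$ three-cells along the elements given by the columns of $\Omega$, and call the resulting complex $X$. Here we regard the chains of the universal cover as right modules. Then $\pi_1(X)=\Lambda_n$, and $H_3(X,V)=\ker(\Omega|V)$ for every $\Lambda_n$-module $V$. Thm.\ \ref{thm:matrix}, applied to $G=\phi_{p^i,\theta}(\Lambda_n)$, gives
$$b_3(X_i)\asymp p^{(d-j-23)i}\cdot p^{(3+\alpha)i}=p^{\beta di}\asymp[X_i:X]^\beta.$$

Finally, replace $X$ by a homotopy equivalent simplicial $3$-complex in $\R^8$. Let $W$ be a regular neighbourhood of it and $N=\partial W$. As $X$ has codimension $5$, we have $\pi_1(N)=\pi_1(W)=\Lambda_n$. Moreover, $H_k(W_i,N_i)\cong H^{8-k}(X_i)=0$ for $k=3,4$. So $b_3(N_i)=b_3(X_i)$.
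\end{proof}

\subsection{Towers with vanishing first Betti numbers}

\begin{thm}\label{thm:undecidable}
Fix a prime $p$. No algorithm decides, given a finite $2$-complex $X$ and an epimorphism $\pi_1(X)\to SL_8(\Z)$, whether $b_1(X_i)=0$ for all $i$.
\end{thm}
\begin{proof}
Given a two-counter machine, let $\cP$ be the program of Lem.\ \ref{lem:minsky}. Let $\Omega$ be its matrix for $n=8$, specialized at $t=0$. Apply Lem.\ \ref{lem:group} with $\Gamma=SL_8(\Z)$, and let $X$ be the presentation complex of $\pi$. Once presentations of $SL_8(\Z)$ and of the $H_j$ have been fixed, all these constructions are effective. As $SL_8(\Z)$ is FAb, \eqref{eq:shapiro} and Thm.\ \ref{thm:matrix} show that $b_1(X_i)$ is a positive multiple of $Z_\cP(p^i,0)$. So all $b_1(X_i)$ vanish if and only if the machine, started at $(0,0)$, never stops. This is undecidable by Minsky \cite[Ch.\ 14]{minsky}.
\end{proof}

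\subsection{}
Thm.\ \ref{thm:main} shows that all exponents occur when the $p$-adic group is allowed to vary. We have not determined the set of exponents for a fixed group of dimension $d$, which by \eqref{eq:blls} omits the interval $(1-\frac1d,1)$. Moreover, Lem.\ \ref{lem:average} requires an FAb group with infinite image, and this is impossible in a solvable group. The following cases are therefore not covered by our method.

\begin{quest}
Can a growth exponent outside $\frac1d\Z$ occur
\begin{enumerate}
\item[(i)] in a $p$-adic analytic tower whose group is solvable?
\item[(ii)] in a cofinal $p$-adic analytic tower of hyperbolic $3$-manifolds?
\end{enumerate}
\end{quest}

\end{document}
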